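\documentclass[12pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{nonothm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\Sph}{\mathbb S}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\Prz}{\mathrm{Pr}}
\newcommand{\Catd}{\mathrm{Cat}^{\mathrm{dual}}}
\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\Top}{\mathrm{Top}}
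\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Eq}{Eq}

\title[Fourier--Mukai partners of closed manifolds]{Pontryagin classes and Fourier--Mukai partners of closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Two spaces are \emph{Fourier--Mukai partners} if their $\infty$-categories of derived sheaves of abelian groups are equivalent. We prove that a simply connected closed topological manifold has only finitely many partners among manifolds, up to homeomorphism. It is its own only partner in several cases, including all spheres and all of dimension five. The proof rests on two invariance theorems. The first says that an equivalence between the derived categories of closed orientable manifolds preserves rational Pontryagin classes, which extends Novikov's theorem from homeomorphisms to derived equivalences. The classes are read off from an invariant of dualizable Calabi--Yau categories, the \emph{Wu map}, obtained by applying the Tate diagonal to the Euler form on continuous $K$-theory. The second says that, in the simply connected case, the derived category with integer coefficients determines the stable homotopy type.
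\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\begin{quote}\footnotesize
``Well! I've often seen a cat without a grin,'' thought Alice; ``but a grin without a cat!''\\
--- \textit{Alice's Adventures in Wonderland}, Lewis Carroll
\end{quote}
\medskip

We study a problem that was raised, for general spaces, by Harr~\cite{Harr}.
\begin{ques}\label{ques:main}
To what extent is a closed manifold determined by its derived category of sheaves?
\end{ques}
Write $\Shv(X)$ for the $\infty$-category of sheaves on $X$ with values in $\mathrm D(\ZZ)$. Spaces $X$ and $Y$ are \emph{Fourier--Mukai (FM) partners} if $\Shv(X)\simeq\Shv(Y)$ as $\infty$-categories. Harr asks whether well-behaved partners must be homeomorphic, and obtains reconstruction results for graphs, surfaces and the $3$-sphere.

The difficulty is that an equivalence need not respect tensor products. If it does, the spaces are homeomorphic by a theorem of Aoki, see~\cite[\S1]{Harr}. In general it can be far from any map of spaces. For example, every contact isotopy of the cosphere bundle of a closed smooth manifold gives an autoequivalence~\cite{GKS}, and this typically spreads a skyscraper sheaf over an open set. The main source of invariants is the following result.
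\begin{nonothm}[Efimov~{\cite[Thm~0.2]{Efimov}}]
For a locally compact Hausdorff space $X$ and a finitary localizing invariant $E$, there is a natural equivalence
\[E(\Shv(X))\simeq\Gamma_c(X;E(\mathrm D(\ZZ))).\]
\end{nonothm}
For a closed manifold the right-hand side depends only on the homotopy type, and so does the subcategory of compact objects. But one homotopy type can contain infinitely many closed manifolds. The manifolds homotopy equivalent to $\mathbb{CP}^3$ already realize infinitely many values of the first Pontryagin class~\cite{Wall}. We know of no earlier result that separates the derived categories of two homotopy equivalent simply connected closed manifolds.

\subsection{Statement of results}
All manifolds are topological unless we say otherwise. An equivalence $\Phi\colon\Shv(M)\simeq\Shv(N)$ is automatically $\ZZ$-linear (Lemma~\ref{lem:linear}). It therefore induces an isomorphism of Hochschild cohomology rings, which we denote by
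\[\phi\colon H^*(M;\ZZ)\xrightarrow{\ \sim\ }H^*(N;\ZZ).\]
Our first result is that $\phi$ preserves Pontryagin classes.

\begin{mainthm}\label{main:pontryagin}
Let $M$ be a closed connected orientable manifold, let $N$ be a manifold, and let $\Phi\colon\Shv(M)\simeq\Shv(N)$ be an equivalence. Then $N$ is closed, connected, orientable and of the same dimension as $M$, and
\[\phi(p_i(M))=p_i(N)\in H^{4i}(N;\QQ)\qquad\text{for all }i.\]
\end{mainthm}
When $\Phi$ comes from a homeomorphism, this is Novikov's theorem~\cite{Novikov}. To prove it we introduce the \emph{Wu map} of a dualizable category with a suitable Calabi--Yau structure. Serre duality makes the Euler form on $K$-theory symmetric, and the Wu map is extracted from this symmetry by the Tate diagonal. For $\Shv(M)$ it turns out to be the pairing with the Hirzebruch class of $M$ (Theorem~\ref{thm:index}).

The idea that signatures are recorded by the Tate construction of the duality on $K$-theory is due to Weiss and Williams~\cite{WW2,WW3}. Ranicki and Weiss~\cite{RW} construct Pontryagin classes from self-dual sheaf-like objects. Both approaches start from a self-duality supplied by the manifold, and $\Phi$ need not respect such a duality. We work instead with the tautological duality of $\cD\otimes\cD^\vee$, which every equivalence respects. For signature-type derived invariants in algebraic geometry, see~\cite{Abuaf}.

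Our second result says that the sphere spectrum can be seen with integer coefficients.

\begin{mainthm}\label{main:stable}
In the situation of Theorem~\ref{main:pontryagin}, suppose that $M$ is simply connected. Then $N$ is simply connected, and $\phi$ is induced by an equivalence of spectra $\Sigma^\infty_+N\simeq\Sigma^\infty_+M$.
\end{mainthm}
In particular, $\phi$ preserves Steenrod operations and Stiefel--Whitney classes. We combine these theorems with work of Campos, Petersen, Robert-Nicoud and Wierstra~\cite{CPRW} and with Sullivan's arithmetic methods~\cite{Sullivan}. This answers Question~\ref{ques:main} up to finite ambiguity for all simply connected closed manifolds.

\begin{mainthm}\label{main:finite}
Let $M$ be a simply connected closed manifold. Up to homeomorphism, only finitely many manifolds are FM partners of $M$.
\end{mainthm}
The analogous finiteness statement for smooth projective varieties was conjectured by Kawamata~\cite{Kawamata} and disproved by Lesieutre~\cite{Lesieutre}. In the following cases we can remove the ambiguity.

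\begin{mainthm}\label{main:reconstruction}
Let $M$ be a simply connected closed manifold, and let $N$ be a manifold that is an FM partner of $M$. Then $N$ is homeomorphic to $M$ if
\begin{enumerate}[label=(\roman*)]
\item $M$ is a sphere;
\item $M$ has dimension five;
\item $M$ is $(4k-1)$-connected of dimension $8k$ for some $k\geq1$; or
\item $M$ and $N$ are smooth, and $M$ either has dimension four, or has dimension six and torsion-free homology.
\end{enumerate}
\end{mainthm}

\begin{rmk}
We do not prove that FM partners among simply connected closed manifolds are always homeomorphic, or even always homotopy equivalent. Our methods leave open a finite amount of unstable homotopy theory and the torsion part of the normal invariant. We also make no claim about partners that are not manifolds.
\end{rmk}

\section{Notation and terminology}
\begin{enumerate}[wide,labelindent=10pt,itemsep=6pt,label=\Roman*.,ref=\Roman*]
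\item All categories are $\infty$-categories. Manifolds are Hausdorff, second-countable and without boundary. We write $\cL(X)$ for the total Hirzebruch class of a manifold $X$. Its components and the rational Pontryagin classes are universal polynomials in each other.

\item Let $\Prz$ be the category of presentable stable $\ZZ$-linear categories and linear colimit-preserving functors. Its unit is $\one=\mathrm D(\ZZ)$. We write $F^R$ for the right adjoint of a functor and $F^\vee$ for its dual. The subcategory $\Catd\subseteq\Prz$ consists of the dualizable categories and the \emph{strongly continuous} functors, meaning those for which $F^R$ preserves colimits.

\item\label{item:kernels} For a locally compact Hausdorff space $X$ and a ring spectrum $R$, let $\Shv(X;R)$ be the category of sheaves of $R$-modules. We use the six operations as in~\cite{Volpe}. The letters $p$ and $\Delta$ denote the map to a point and the diagonal, and $\omega_X=p^!\ZZ$. For $A\subseteq X$ closed, $\ZZ_A$ is the constant sheaf on $A$ extended by zero.

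If $R$ is commutative, then $\Shv(X;R)$ is self-dual via $\Gamma_c(X;{-}\otimes{-})$, and the dual of $f^*$ is $f_!$. Linear functors between categories of sheaves correspond to sheaves on the product, called \emph{kernels}. The identity has kernel $\Delta_*R_X$, so its endomorphism ring is $\Gamma(X;R)$. This defines the isomorphism $\phi$.

\item\label{item:compact} For a manifold $X$ and an associative ring $A$, the compact objects of $\Shv(X;A)$ are the locally constant sheaves with perfect stalks and compact support~\cite{HarrCompact,Efimov}.

\item\label{item:motives} Let $U\colon\Catd\to\Mot$ be the universal finitary localizing invariant. It is symmetric monoidal, and continuous $K$-theory is given by $K(\cD)=\Hom(U(\one),U(\cD))$, see~\cite{BGT,HSS,Efimov,EfimovRigid}. Efimov's theorem gives
\begin{equation}\label{eq:efimov}
U(\Shv(X))\simeq\Gamma_c(X;\Sph)\otimes U(\one),
\end{equation}
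compatibly with proper pullback, with extension by zero from open subsets, and with the resulting cofiber sequences. So each $x\in\pi_{-m}\Gamma_c(X;\Sph)$ defines a class $\bar x\in K_{-m}(\Shv(X))$.

Let $\iota\in K_{-1}(\Shv(\RR))$ be the class of a generator of $\pi_{-1}\Gamma_c(\RR;\Sph)$, chosen as the boundary of $1$ for the inclusion $(0,1)\subseteq(0,1]$. External product with $\iota$ corresponds to the suspension isomorphism, since both are the boundary map for $X\times(0,1)\subseteq X\times(0,1]$.

\item\label{item:HH} The Hochschild homology $\HH(\cD)\in\mathrm D(\ZZ)$ is the trace of $\id_\cD$. It is a symmetric monoidal finitary localizing invariant with $\HH(\one)=\ZZ$. Thus~\eqref{eq:efimov} identifies $\HH_{-m}(\Shv(X))$ with $H^m_c(X;\ZZ)$, and the Dennis trace becomes a map
\[\ch\colon K_{-m}(\Shv(X))\longrightarrow H^m_c(X;\ZZ).\]
It sends $\bar x$ to the Hurewicz image of $x$.
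\end{enumerate}

\medskip
We record two general facts about equivalences.

\begin{lem}\label{lem:linear}
For locally compact Hausdorff spaces $X$ and $Y$, every equivalence $\Shv(X)\simeq\Shv(Y)$ refines to a $\ZZ$-linear equivalence.
\end{lem}
\begin{proof}
It suffices to show that $\Shv(X)$ has a unique $\ZZ$-linear structure. Such a structure is a map of $E_2$-rings from $\ZZ$ to the ring spectrum $C$ of endomorphisms of the identity, formed among all colimit-preserving functors~\cite[\S4.8.5]{HA}. These functors form the category $\Shv(X\times X;\ZZ\otimes_\Sph\ZZ)$. The identity corresponds to $\Delta_*\ZZ_X$, which lies in the heart of the standard t-structure. Hence $\tau_{\geq0}C$ is a discrete ring, and the space of $E_2$-maps $\ZZ\to C$ is contractible.
\end{proof}

\begin{lem}\label{lem:ch}
Let $\Phi\colon\Shv(M)\simeq\Shv(N)$ be an equivalence, where $M$ and $N$ are closed connected manifolds. There is a sign $\epsilon$ such that $\ch\circ\,\Phi_*=\epsilon\,\phi\circ\ch$ in all degrees.
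\end{lem}
\begin{proof}
Let $X$ be a compact connected ANR. The complex $\HH(\Shv(X))=p_!\Delta^*\Delta_*\ZZ_X$ is free of rank one over $\End(\id)=\Gamma(X;\ZZ)$, on a generator of degree zero. The class $1_X$ of the compact object $\ZZ_X$ generates $\HH_0\cong\ZZ$ by~\eqref{eq:efimov}. So $a\mapsto a\cdot1_X$ is a bijection $H^m(X;\ZZ)\to\HH_{-m}(\Shv(X))$. It is natural in $X$, because $a\cdot 1_X$ is the trace of the endomorphism $a$ of $\ZZ_X$.

Composing with the identification in~\ref{item:HH} gives a natural automorphism of $H^m({-};\ZZ)$. Any such automorphism is a sign depending only on $m$. The lemma follows, since $\Phi_*(a\cdot1_M)=\phi(a)\cdot\Phi_*(1_M)$ and $\Phi_*(1_M)=\pm1_N$.
\end{proof}

\section{The Wu map of a dualizable category}
If $b$ is a symmetric bilinear form on a lattice, then $x\mapsto b(x,x)\bmod 2$ is additive. For an intersection form, this functional is given by a Wu class. In this section we carry out the same construction for the Euler form on the $K$-theory spectrum of a category. The role of $\ZZ/2$ is played by the Tate construction $K(\ZZ)^{tC_2}$, which is large enough to record signatures.

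\subsection{Recollection on dualities}
The assignments $\cD^\dagger=\cD^\vee$ and $F^\dagger=(F^R)^\vee$ define a covariant involution of $\Catd$. We need it as a coherent symmetric monoidal action of $C_2$, so we spell out a model.

Consider triples $(\cD,\cE,B)$, where $B\colon\cD\otimes\cE\to\one$ is a functor in $\Prz$. A morphism to $(\cD',\cE',B')$ consists of functors $F\colon\cD\to\cD'$ and $G\colon\cE\to\cE'$ and a transformation $\alpha\colon B\to B'\circ(F\otimes G)$. Formally, we take the cartesian fibration classified by the lax symmetric monoidal functor $\Fun^L({-},\one)$ and pull it back along $\otimes\colon\Prz\times\Prz\to\Prz$. The result is a symmetric monoidal category on which $C_2$ acts by exchanging $\cD$ and $\cE$.

Now restrict to the triples for which $B$ is a perfect pairing, and to the morphisms for which $\alpha$, read as a transformation $\id\to G^\vee F$, is the unit of an adjunction. The dual of an adjunction $F\dashv G^\vee$ is an adjunction $G\dashv F^\vee$, so this subcategory is stable under $C_2$. Duals and adjoints are unique up to contractible choice, so forgetting $\cE$ and $B$ identifies it with $\Catd$. This is the desired action. On compactly generated categories it replaces the category of compact objects by its opposite.

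\begin{defn}
A \emph{category with duality} is an object of $(\Catd)^{hC_2}$. Explicitly, it is a dualizable category $\cD$ with a symmetric perfect pairing $B\colon(\cD\otimes\cD)_{hC_2}\to\one$. A morphism $(\cD,B)\to(\cD',B')$ is a strongly continuous functor $F$ together with a point
\[\alpha\in\Map(B,B'\circ(F\otimes F))^{hC_2}\]
whose mate $F^R\to F^\vee$ is an equivalence.
\end{defn}

A functor $F$ in $\Catd$ is fully faithful exactly when its unit $\alpha$ is an equivalence, and this condition is symmetric. So the involution preserves fully faithful functors. Being an autoequivalence, it also preserves colimits, and hence short exact sequences. The universal property of $U$ therefore extends the action to $\Mot$.

Both $U$ and the unit functor $i\colon\mathrm{Sp}\to\Mot$ are then equivariant and symmetric monoidal, and $K=i^RU$. It follows that $K$ refines to a lax symmetric monoidal functor from categories with duality to spectra with $C_2$-action. For small stable categories with duality this is the usual action. Indeed, by the universal property of $K$-theory, only one equivariant structure is compatible with the map from the groupoid of objects.

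\begin{lem}\label{lem:hyperbolic}
Let $q\colon(\cD,B)\to(\cD',B')$ be a morphism of categories with duality such that $q^R$ is fully faithful. Suppose that $\ker q=\cA_+\times\cA_-$, and that $B$ vanishes on $\cA_+\otimes\cA_+$ and on $\cA_-\otimes\cA_-$. Then $K(\cD)^{tC_2}\to K(\cD')^{tC_2}$ is an equivalence.
\end{lem}
\begin{proof}
The kernel is the fiber of $q$ in $\Catd$, so it inherits a duality. Its pairing is the restriction of $B$, because the inclusion is fully faithful. By assumption this pairing identifies $\cA_+^\dagger$ with $\cA_-$. So the generator of $C_2$ exchanges the summands of $K(\ker q)=K(\cA_+)\oplus K(\cA_-)$. Hence $K(\ker q)$ is induced from the trivial group, and its Tate construction vanishes. Now apply the localization sequence.
\end{proof}

Let $\one(n)$ be the category $\mathrm D(\ZZ)$ with the pairing $(V,W)\mapsto V\otimes W\otimes\ZZ[n]$, where $C_2$ acts on $\ZZ[n]$ by $(-1)^n$. Then $\one(n)=\one(1)^{\otimes n}$. If $4$ divides $n$, the shift by $n/2$ gives an equivalence $\one(n)\simeq\one(0)$. Put
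\[T(n)=K(\one(n))^{tC_2}.\]
There are products $T(n)\otimes T(n')\to T(n+n')$.

\begin{thm}[{Calm\`es et al.~\cite[Thms~1 and~2]{CDH}}]\label{thm:hlp}
The Weiss--Williams map from symmetric $L$-theory induces isomorphisms $L^s_j(\ZZ)\otimes\ZZ_2\cong\pi_jT(0)$ for $j\geq0$.
\end{thm}
Recall that $L^s_j(\ZZ)$ is $\ZZ,\ZZ/2,0,0$ for $j\equiv0,1,2,3\pmod4$, where $\ZZ$ is detected by the signature. We use two consequences.
\begin{enumerate}[label=(T\arabic*)]
\item If $j>0$ is not divisible by $4$, then $\pi_jT(0)$ is finite.
\item We have $\pi_0T(0)=\ZZ_2$. A morphism $\one(0)\to\one(0)$ is a perfect complex with a nondegenerate symmetric form, and it sends $1\in\pi_0T(0)$ to the signature of that form.
\end{enumerate}

\subsection{Symmetric Calabi--Yau structures}
A symmetric monoidal category with an action of $C_2$ has a symmetric monoidal \emph{norm} functor $\Nm(x)=x\otimes x^\dagger$, with values in its homotopy fixed points. Norms commute with equivariant symmetric monoidal functors. In particular, $\Nm\cD=\cD\otimes\cD^\vee$ is a category with duality for every dualizable $\cD$. Its pairing is
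\[(d\otimes e,\ d'\otimes e')\longmapsto\ev(d,e')\otimes\ev(d',e).\]
Apply $\Nm$ to the counit $iK(\cD)\to U(\cD)$ and pass to the adjoint map. This gives a $C_2$-equivariant map
\begin{equation}\label{eq:norm}
K(\cD)\otimes K(\cD)\longrightarrow K(\Nm\cD),
\end{equation}
which is a lax symmetric monoidal natural transformation in $\cD$.

\begin{defn}
A \emph{symmetric Calabi--Yau structure of dimension $n$} on a dualizable category $\cD$ is a refinement of the evaluation functor to a morphism of categories with duality
\[\ev\colon\Nm\cD\longrightarrow\one(n).\]
The \emph{Wu map} of such a structure is the composite
\[w_\cD\colon K(\cD)\longrightarrow(K(\cD)\otimes K(\cD))^{tC_2}\longrightarrow K(\Nm\cD)^{tC_2}\xrightarrow{\ \ev\ }T(n).\]
The first arrow is the Tate diagonal, and the second is induced by~\eqref{eq:norm}.
\end{defn}

The Tate diagonal is a lax symmetric monoidal natural transformation of functors on spectra~\cite[\S III.3]{NS}. The Wu map is therefore a map of spectra, and it has the following properties.
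\begin{enumerate}[label=(W\arabic*),itemsep=3pt]
\item Let $F\colon\cD'\to\cD$ be strongly continuous and fully faithful, for example an equivalence. Then $\ev\circ\Nm(F)\simeq\ev$, so a structure on $\cD$ restricts to one on $\cD'$. We have $w_\cD\circ F_*=w_{\cD'}$.
\item Structures on $\cD$ and $\cD'$ give a structure on $\cD\otimes\cD'$, and
\[w_{\cD\otimes\cD'}(\xi\times\xi')=w_\cD(\xi)\,w_{\cD'}(\xi').\]
\item Let $F\in\cD$ be a compact object, viewed as a strongly continuous functor $\one\to\cD$. Then $w_\cD[F]$ is the image of $1\in\pi_0T(0)$ under the morphism $\ev\circ\Nm(F)\colon\one(0)\to\one(n)$.
\end{enumerate}

\subsection{Orientations in topology}
We identify orientations of an $n$-manifold $X$ with Thom classes in $H^n(X^2,X^2\setminus\Delta(X);\ZZ)$. We orient a product by the external product of Thom classes. This agrees with the usual convention up to a sign that depends only on the dimensions.

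\begin{prop}\label{prop:orientations}
Let $X$ be a nonempty manifold of dimension $d$. The space of symmetric Calabi--Yau structures of dimension $n$ on $\Shv(X)$ is empty if $n\neq d$. If $n=d$, it is the discrete set of orientations of $X$. This identification is compatible with products, and with restriction along $j_!$ for open embeddings $j$.
\end{prop}
\begin{proof}
We have $\Nm\Shv(X)=\Shv(X^2)$, with pairing $B(F,G)=\Gamma_c(X^2;F\otimes\sigma^*G)$, where $\sigma$ swaps the factors. The evaluation is $p_!\Delta^*$. Its right adjoint is $V\mapsto\Delta_*\omega_X\otimes V$, which preserves colimits. Its dual with respect to $B$ and the pairing of $\one(n)$ is $V\mapsto\Delta_*\ZZ_X[n]\otimes V$.

Passing to mates therefore identifies the space of transformations
\[\alpha\colon B\longrightarrow(\ev\otimes\ev)[n]\]
with $\Map(\omega_X,\ZZ_X[n])$. This space contains an equivalence only if $n=d$ and $X$ is orientable, so assume that this is the case. The space is then a discrete group, with one factor $\ZZ$ for each component of $X$. The mate of $\alpha$ is an equivalence exactly when $\alpha$ is a generator in each factor.

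To compute the action of $C_2$, we use kernels. The functors $B$ and $\ev\otimes\ev$ have kernels $\ZZ_P$ and $\ZZ_Q$ on $X^4$, where
\[P=\{x_1=x_4,\ x_2=x_3\},\qquad Q=\{x_1=x_2,\ x_3=x_4\}.\]
Here $Q\cong X^2$, and $P\cap Q$ is the diagonal of $Q$. So $\alpha$ is a class in
\[\pi_0\Map(\ZZ_P,\ZZ_Q[n])=H^n(X^2,X^2\setminus\Delta(X);\ZZ),\]
and its mate is an equivalence exactly when it is a Thom class.

The group $C_2$ acts on $X^4$ by $(x_1,x_2,x_3,x_4)\mapsto(x_3,x_4,x_1,x_2)$, which swaps the two factors of $Q$. This multiplies a Thom class by $(-1)^n$, and that sign cancels the one in the definition of $\one(n)$. So $C_2$ acts trivially on a discrete set, and the homotopy fixed points are the set itself.

Finally, $\Nm(j_!)=(j\times j)_!$. Thus restricting a structure along $j_!$ restricts the map of kernels. Likewise, tensoring two structures gives the external product of the maps of kernels.
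\end{proof}

We write $w_X$ for the Wu map of $\Shv(X)$ when $X$ is an oriented manifold.

\begin{lem}\label{lem:signature}
Let $Z$ be a closed oriented manifold of dimension $d\equiv0\pmod 4$. Under the identification $\pi_0T(d)\cong\pi_0T(0)=\ZZ_2$, we have $w_Z[\ZZ_Z]=\pm\sign(Z)$, with a sign that depends only on $d$.
\end{lem}
\begin{proof}
The compact object $\ZZ_Z$ is the functor $p^*\colon\one\to\Shv(Z)$, and $(p^*)^\dagger=(p_!)^\vee=p^*$. Hence $\ev\circ\Nm(p^*)$ is the complex $V=\Gamma(Z;\ZZ)$ with the copairing
\[\ZZ\longrightarrow\Gamma(P;\ZZ)\xrightarrow{\ \alpha\ }\Gamma(Q;\ZZ)[d]=V\otimes V[d].\]
This is the image of the Thom class in $H^d(Z^2;\ZZ)$, that is, the class of the diagonal. In the middle degree it is inverse to the intersection form, up to a universal sign. Now apply (W3) and (T2).
\end{proof}

\subsection{The Wu map of the real line}
The next calculation is the reason that the Wu map detects more than the signature. Put
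\[u=w_\RR(\iota)\in\pi_{-1}T(1).\]

\begin{prop}\label{prop:line}
Multiplication by $u$ is an equivalence $\Sigma^{-1}T(n)\to T(n+1)$ for every $n\geq0$.
\end{prop}
\begin{proof}
The map factors as
\begin{align*}
\Sigma^{-1}T(n)&\longrightarrow\big((\Sph^{-1})^{\otimes2}\otimes K(\one(n))\big)^{tC_2}\\
&\longrightarrow K\big(\Nm\Shv(\RR)\otimes\one(n)\big)^{tC_2}\xrightarrow{\ \ev\ }T(n+1).
\end{align*}
The first arrow is multiplication by the Tate diagonal of $\Sph^{-1}$. Multiplication by the Tate diagonal of $\Sph^1$ is inverse to it. The second arrow is an equivalence because $\iota\colon\Sigma^{-1}U(\one)\to U(\Shv(\RR))$ is an equivalence, and hence so is its norm.

For the third arrow, give $\Shv(\RR)$ the symmetric pairing $\Gamma_c(\RR;F\otimes G)$. In the notation of Proposition~\ref{prop:orientations}, the Thom class factors as $\ZZ_P\to\ZZ_{P\cap Q}\to\ZZ_Q[1]$. This factors $\ev$ into two morphisms of categories with duality,
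\[\Shv(\RR^2)\xrightarrow{\ \Delta^*\ }\Shv(\RR)\xrightarrow{\ p_!\ }\one(1),\]
whose mates are the equivalences $\Delta_*\simeq\Delta_!$ and $p^!\simeq p^*[1]$. The right adjoints $\Delta_*$ and $p^!$ are fully faithful. We check that both morphisms satisfy the hypothesis of Lemma~\ref{lem:hyperbolic}. This suffices, since tensoring with $\one(n)$ only shifts the underlying pairings.

The kernel of $\Delta^*$ is $\Shv(\{x<y\})\times\Shv(\{x>y\})$. The swap $\sigma$ exchanges the two half-planes, so the pairing vanishes on each factor.

For $p_!$ we use Tamarkin's projectors~\cite{Tamarkin}. Let $*$ denote convolution with proper supports, and put $e_+=\ZZ_{[0,\infty)}$ and $e_-=\ZZ_{(-\infty,0]}$. A closed half-line has no compactly supported cohomology. Therefore $p_!e_\pm=0$ and $e_+*e_-=0$. There is a cofiber sequence
\[\ZZ_\RR\longrightarrow e_+\oplus e_-\longrightarrow\ZZ_{\{0\}},\]
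and $F*\ZZ_\RR=p^*p_!F$. So on $\ker p_!$ the identity is the direct sum of the functors ${-}*e_+$ and ${-}*e_-$, and these annihilate each other. Hence $\ker p_!=\cA_+\times\cA_-$, where $\cA_\pm$ is the image of ${-}*e_\pm$.

The reflection $r(t)=-t$ exchanges $\cA_+$ and $\cA_-$. Also, $\Gamma_c(\RR;F\otimes G)$ is the stalk of $F*r^*G$ at $0$. If $F$ and $G$ lie in the same factor, this convolution vanishes because $e_+*e_-=0$.
\end{proof}

\subsection{The Wu map of a closed manifold}
\begin{thm}\label{thm:index}
Let $0\leq m\leq n$ with $m\equiv n\pmod4$. There is a nonzero element $c_{n,m}\in\pi_{-m}T(n)\otimes\QQ$ with the following property. For every closed oriented $n$-manifold $X$ and every $\xi\in K_{-m}(\Shv(X))\otimes\QQ$,
\[w_X(\xi)=\big\langle\ch(\xi)\cup\cL(X),[X]\big\rangle\,c_{n,m}.\]
\end{thm}
\begin{proof}
By~\eqref{eq:efimov} we have
\begin{equation}\label{eq:decomposition}
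K_{-m}(\Shv(X))\otimes\QQ=\bigoplus_{j\geq0}K_j(\ZZ)\otimes\pi_{-m-j}\Gamma(X;\Sph)\otimes\QQ.
\end{equation}
So it is enough to treat classes $\xi=b\times\bar x$ with $b\in K_j(\ZZ)$.

\smallskip
\noindent\textit{Case 1: $j>0$.} Then $\ch(\xi)=0$, since $\HH_j(\one)=0$. By (W2) we have $w_X(\xi)=w_\one(b)\,w_X(\bar x)$, where $w_\one(b)\in\pi_jT(0)$. If $4$ does not divide $j$, then $w_\one(b)$ is torsion by (T1). If $4$ divides $j$, then $b$ is torsion by Borel's theorem~\cite{Borel}. In either case both sides of the formula vanish.

\smallskip
\noindent\textit{Case 2: $j=0$.} We may take $\xi=\bar x$ with $x\in\pi_{-m}\Gamma(X;\Sph)$. Put $s=n+2$, and represent $x$ by a based map from the one-point compactification of $X\times\RR^s$ to $S^{m+s}$. By topological transversality~\cite[Essay~III]{KS},~\cite[\S9.5]{FQ}, we may assume that this map is the collapse onto an open subset
\[\gamma\colon Z\times\RR^{m+s}\hookrightarrow X\times\RR^s,\]
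followed by the projection to $\RR^{m+s}$. Here $Z$ is a closed manifold of dimension $n-m$. We orient it so that $\gamma$ preserves orientations. The naturality of~\eqref{eq:efimov} gives
\[\bar x\times\iota^{\times s}=\gamma_!\big([\ZZ_Z]\times\iota^{\times(m+s)}\big).\]
By (W1), (W2) and Proposition~\ref{prop:orientations}, it follows that
\[w_X(\bar x)\,u^s=w_Z[\ZZ_Z]\,u^{m+s}.\]
Proposition~\ref{prop:line} allows us to cancel $u^s$. Let $g\in\pi_0T(n-m)\cong\ZZ_2$ correspond to $1$. Then Lemma~\ref{lem:signature} gives
\[w_X(\bar x)=\pm\sign(Z)\,g\,u^m.\]

The submanifold $Z$ has trivial normal bundle and is Poincar\'e dual to $\pm\ch(\bar x)$. So the signature theorem for topological manifolds gives
\[\sign(Z)=\pm\big\langle\ch(\bar x)\cup\cL(X),[X]\big\rangle.\]
All of these signs depend only on $n$ and $m$. The formula therefore holds with $c_{n,m}=\pm g\,u^m$. This element has infinite order by Proposition~\ref{prop:line}.
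\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:pontryagin}]
By Lemma~\ref{lem:linear} we may take $\Phi$ to be linear. The manifold $N$ is connected because $H^0(N;\ZZ)\cong H^0(M;\ZZ)=\ZZ$. The object $\Phi(\ZZ_M)$ is compact and nonzero, so $N$ is compact by~\ref{item:compact}.

Let $n=\dim M$, choose an orientation of $M$, and transport the corresponding symmetric Calabi--Yau structure along $\Phi$. By Proposition~\ref{prop:orientations}, the manifold $N$ has dimension $n$ and the transported structure comes from an orientation of $N$. By (W1) we have $w_N\circ\Phi_*=w_M$.

Let $a\in H^m(M;\QQ)$ with $m\equiv n\pmod4$ and $0\leq m\leq n$. The summand $j=0$ of~\eqref{eq:decomposition} contains a class $\xi$ with $\ch(\xi)=a$. By Lemma~\ref{lem:ch} we have $\ch(\Phi_*\xi)=\epsilon\,\phi(a)$. Applying Theorem~\ref{thm:index} to both manifolds gives
\begin{equation}\label{eq:compare}
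\langle a\cup\cL(M),[M]\rangle=\epsilon\,\langle\phi(a)\cup\cL(N),[N]\rangle.
\end{equation}
The case $m=n$ says that $\langle b,[M]\rangle=\epsilon\langle\phi(b),[N]\rangle$ for all $b\in H^n(M;\QQ)$. Since $\phi$ is multiplicative, \eqref{eq:compare} becomes
\[\langle\phi(a)\cup\phi(\cL(M)),[N]\rangle=\langle\phi(a)\cup\cL(N),[N]\rangle.\]
Poincar\'e duality now gives $\phi(\cL(M))=\cL(N)$.
\end{proof}

\section{Lifting to the sphere spectrum}
Throughout this section, $M$ is a simply connected closed $n$-manifold, $N$ is a manifold, and $\Phi\colon\Shv(M)\simeq\Shv(N)$ is a linear equivalence. By Theorem~\ref{main:pontryagin}, $N$ is a closed connected $n$-manifold.

\subsection{Constant sheaves}
The first step of the next proof is familiar from the study of exact Lagrangians in cotangent bundles~\cite{FSS,Nadler}.

\begin{prop}\label{prop:constant}
After composing $\Phi$ with a shift, we have $\Phi(\ZZ_M)\simeq\ZZ_N$. Moreover, $N$ is simply connected.
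\end{prop}
\begin{proof}
The object $E=\Phi^{-1}(\ZZ_N)$ is compact. It is therefore locally constant with perfect stalks. For a prime $\ell$, the sheaf $E_\ell=E\otimes\FF_\ell\in\Shv(M;\FF_\ell)$ has endomorphism ring $\Gamma(N;\FF_\ell)$. Its cohomology sheaves are constant, since $M$ is simply connected. Let $a\leq b$ be the extreme degrees in which they are nonzero. Then
\[H^{a-b}(N;\FF_\ell)=\Hom(\mathcal H^bE_\ell,\mathcal H^aE_\ell)\neq0,\]
so $a=b$. Since $H^0(N;\FF_\ell)=\FF_\ell$, the sheaf $\mathcal H^aE_\ell$ has rank one. This holds for every $\ell$, so the stalks of $E$ are shifts of $\ZZ$. Thus $E$ is a shift of $\ZZ_M$.

Normalize $\Phi$ so that $\Phi(\ZZ_M)\simeq\ZZ_N$. By linearity, $\Phi(A_M)\simeq A_N$ for every abelian group $A$. Let $\pi=\pi_1N$, and let $F$ be the local system of free $\ZZ[\pi]$-modules of rank one given by the universal cover. It is a compact object of
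\[\Shv(N;\ZZ[\pi])=\Shv(N)\otimes\mathrm D(\ZZ[\pi]).\]
So $\Phi^{-1}(F)$ is compact in $\Shv(M;\ZZ[\pi])$. Its underlying sheaf is therefore bounded, with constant cohomology sheaves $(A^i)_M$.

Apply $\Phi$ to the Postnikov filtration of this sheaf. We obtain a finite filtration of $F$ with graded pieces $(A^i)_N[-i]$, in increasing order of $i$. This must be the Postnikov filtration of $F$. Hence $F=(A^0)_N$ is constant, and $\pi$ is trivial.
\end{proof}

From now on we fix an equivalence $\Phi(\ZZ_M)\simeq\ZZ_N$. Shifting $\Phi$ does not change $\phi$. The endomorphisms of the identity act on the constant sheaf, so $\phi$ is also induced by the equivalence of dg algebras
\begin{equation}\label{eq:dga}
\Gamma(M;\ZZ)=\End(\ZZ_M)\xrightarrow{\ \Phi\ }\End(\ZZ_N)=\Gamma(N;\ZZ).
\end{equation}

\subsection{Rigidity under change of coefficients}
For an $E_\infty$-ring $R$, let $\Eq(R)$ be the space of pairs $(\Psi,\theta)$, where $\Psi\colon\Shv(M;R)\to\Shv(N;R)$ is an $R$-linear equivalence and $\theta\colon\Psi(R_M)\simeq R_N$. Base change makes $\Eq$ a functor of $R$.

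\begin{lem}\label{lem:rigid}
The space $\Eq(R)$ is discrete. If $R$ is connective with $\pi_0R=\ZZ$ and has only finitely many nonzero homotopy groups, then $\Eq(R)\to\Eq(\ZZ)$ is injective.
\end{lem}
\begin{proof}
By~\ref{item:kernels}, evaluation at $R_M$ gives an equivalence $\End(\Psi)\to\End(R_N)$. So a pair $(\Psi,\theta)$ has a contractible space of automorphisms, which proves the first claim.

For the second claim, take two pairs with the same image, and compose one with the inverse of the other. We obtain an autoequivalence $\Psi$ of $\Shv(N;R)$ with an equivalence $\theta\colon\Psi(R_N)\simeq R_N$. Its kernel $\cK$ satisfies $\cK\otimes_R\ZZ\simeq\Delta_*\ZZ_N$, compatibly with $\theta$. We must show that $\cK\simeq\Delta_*R_N$, compatibly with $\theta$.

For an $R$-module $I$, evaluation at $R_N$ followed by $\theta$ gives a map
\[\rho_I\colon\Hom_R(\Delta_*R_N,\cK\otimes_RI)\longrightarrow\Gamma(N;I).\]
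Both sides are exact in $I$. If $I$ is restricted from $\ZZ$, then $\cK\otimes_RI\simeq\Delta_*I_N$ and $\rho_I$ is an equivalence. The Postnikov filtration exhibits $R$ as a finite extension of such modules. So $\rho_R$ is an equivalence.

Let $\eta\colon\Delta_*R_N\to\cK$ be the preimage of $1$ under $\rho_R$. It is compatible with $\theta$ by construction. Its base change to $\ZZ$ is the preimage of $1$ under $\rho_\ZZ$, which is the given equivalence. Hence the cofiber of $\eta$ vanishes after tensoring with any module restricted from $\ZZ$. By the Postnikov filtration again, it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:stable}]
It remains to construct the equivalence of spectra. Fix an integer $t>2n$ and consider the cosimplicial $E_\infty$-ring
\[R^\bullet=\tau_{\leq t}\big(\ZZ^{\otimes_\Sph(\bullet+1)}\big).\]
We have $R^0=\ZZ$, and $\pi_0R^\bullet$ is constant with value $\ZZ$.

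The fiber of $\Eq(R^j)\to\Eq(\ZZ)$ over $\Phi$ is nonempty, because $R^j\to\ZZ$ has a section. By Lemma~\ref{lem:rigid} it is contractible. These fibers form a cosimplicial space with contractible totalization, so $\Phi$ lifts to $\Tot\Eq(R^\bullet)$. Taking endomorphisms of constant sheaves gives an equivalence of cosimplicial spectra
\[\Gamma(M;R^\bullet)\simeq\Gamma(N;R^\bullet),\]
which is~\eqref{eq:dga} in degree zero. The spectrum $\Gamma(N;\Sph)$ is finite. After totalizing and composing with the unit, we therefore obtain a map
\begin{equation}\label{eq:almost}
\Gamma(M;\Sph)\longrightarrow\Gamma(N;\Sph)\otimes\Tot R^\bullet
\end{equation}
which induces $\phi$ after base change along $\Tot R^\bullet\to\ZZ$.

We claim that the fiber of $\Sph\to\Tot R^\bullet$ is $\lceil t/2\rceil$-connective. The Adams resolution $\Sph\to\ZZ^{\otimes(\bullet+1)}$ converges, so this fiber is the totalization of $\tau_{>t}(\ZZ^{\otimes(\bullet+1)})$. The $j$th layer of its totalization tower is
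\[\Sigma^{-j}\tau_{>t}\big(\ZZ\otimes(\ZZ/\Sph)^{\otimes j}\big).\]
Since $\ZZ/\Sph$ is $2$-connective, this layer is $\max(t+1-j,j)$-connective. The claim follows.

The spectrum $\Gamma(M;\Sph)$ has cells in degrees $\leq0$, and $\Gamma(N;\Sph)$ is $(-n)$-connective. Since $t>2n$, the map~\eqref{eq:almost} lifts to a map $\Gamma(M;\Sph)\to\Gamma(N;\Sph)$. This is a map of finite spectra that induces $\phi$ on homology, so it is an equivalence. Its dual is the required equivalence $\Sigma^\infty_+N\to\Sigma^\infty_+M$.
\end{proof}

\section{Finiteness and reconstruction}
We keep the assumptions of the previous section. To pass from stable to unstable information, we use the following form of a theorem of Campos, Petersen, Robert-Nicoud and Wierstra.

\begin{nonothm}[{\cite[Thm~A and its proof]{CPRW}}]
Suppose that two $C_\infty$-algebra structures on a graded $\QQ$-vector space are related by an $A_\infty$-isomorphism whose linear part is the identity. Then they are related by a $C_\infty$-isomorphism whose linear part is the identity.
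\end{nonothm}

Take minimal $C_\infty$-models for the rational cochains of $M$ and $N$, and identify their underlying vector spaces by $\phi$. Then~\eqref{eq:dga} gives an $A_\infty$-isomorphism with identity linear part. It restricts to reduced cohomology for degree reasons, because both spaces are simply connected. We conclude that $\phi\otimes\QQ$ is induced by an equivalence of rationalizations $N_\QQ\simeq M_\QQ$.

\begin{defn}
Let $P$ be a simply connected finite complex. A \emph{marked form} of $P$ is a simply connected finite complex $P'$ with an isomorphism $\psi\colon H_*(P';\ZZ)\to H_*(P;\ZZ)$ such that $\psi\otimes\QQ$ is induced by an equivalence $P'_\QQ\to P_\QQ$. Two marked forms are \emph{equivalent} if there is a homotopy equivalence between them that respects the markings.
\end{defn}

By Theorem~\ref{main:stable} and the discussion above, $\Phi$ makes $N$ into a marked form of $M$. The next lemma is a variant of Sullivan's finiteness theorems, which also prescribe lattices in the homotopy groups. Its proof uses the following result.

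\begin{nonothm}[{Sullivan~\cite[Thms~6.1 and~10.3]{Sullivan}, Wilkerson~\cite{Wilkerson}}]
Let $Q$ be a simply connected finite complex. The homotopy classes of self-equivalences of $Q_\QQ$ that act trivially on homology are the rational points of a unipotent algebraic group $\mathbf G$, which acts algebraically on each $\pi_k(Q)\otimes\QQ$. The self-equivalences of $Q$ that act trivially on integral homology map onto an arithmetic subgroup of $\mathbf G(\QQ)$.
\end{nonothm}

\begin{lem}\label{lem:forms}
A simply connected finite complex $P$ has only finitely many marked forms, up to equivalence.
\end{lem}
\begin{proof}
Write $H_k=H_k(P;\ZZ)$, and fix a Moore space $C_k$ of type $(H_{k+1},k)$ for each $k\geq2$. For each marked form $P'$, choose a homology decomposition $P'_2\subseteq P'_3\subseteq\cdots$ as in~\cite[\S4.H]{Hatcher}. Thus $P'_2$ is a Moore space of type $(H_2,2)$, and $P'_{k+1}$ is the cone of a homologically trivial map $\beta'\colon C_k\to P'_k$. The marking identifies the homology of $P'_k$ with $H_{\leq k}$.

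We show by induction on $k$ that the complexes $P'_k$ fall into finitely many classes, up to homotopy equivalences that respect these identifications. This is clear for $k=2$, and for large $k$ it is the lemma.

For the inductive step, fix a representative $Q$ of one class, and consider the marked forms with $P'_k\simeq Q$. We choose these equivalences and regard $\beta'$ as a map to $Q$. Let $\mathbf G$ be as in the theorem above, and let $\Gamma$ be the group of self-equivalences of $Q$ that act trivially on integral homology. Put
\[W=\Hom(H_{k+1},\pi_k(Q)\otimes\QQ).\]
By the universal coefficient sequence, the map $[C_k,Q]\to W$ has finite fibers. Its image is a $\Gamma$-invariant lattice $\Lambda$.

We claim that the maps $\beta'$ all lie in one $\mathbf G(\QQ)$-orbit in $W$. Let $P'$ and $P''$ be two of the marked forms. They have minimal Quillen models $(\mathbb L(V),d')$ and $(\mathbb L(V),d'')$, with $V_j=H_{j+1}\otimes\QQ$, that extend a fixed model $\mathbb L(V_{<k})$ of $Q$. On $V_k$, the differentials represent $\beta'$ and $\beta''$~\cite[\S24]{FHT}. There is an equivalence $P'_\QQ\simeq P''_\QQ$ that respects the markings. It is represented by an isomorphism $f$ of these models whose linear part is the identity.

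For degree reasons, $f$ preserves $\mathbb L(V_{<k})$, and so it defines an element $g\in\mathbf G(\QQ)$. For $v\in V_k$ we have $f(v)=v+z$ with $z\in\mathbb L(V_{<k})$. Therefore $f(d'v)=d''v+d''z$, which says that $g\beta'=\beta''$ in $W$. This proves the claim.

An arithmetic subgroup of a unipotent group is cocompact. So there is a compact set $S\subseteq\mathbf G(\RR)$ with $\Gamma S=\mathbf G(\RR)$. For $y\in W$, every point of $\Lambda\cap\mathbf G(\RR)y$ is then a $\Gamma$-translate of a point of the finite set $\Lambda\cap Sy$. It follows that the maps $\beta'$ lie in finitely many $\Gamma$-orbits of $[C_k,Q]$. Maps in the same orbit have cones that are homotopy equivalent, compatibly with the identifications of their homology. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:finite}]
Every manifold partner of $M$ is a simply connected closed $n$-manifold with the same cohomology ring as $M$. If $n\leq3$, there is at most one such manifold. If $n=4$, there are at most two, by Freedman's classification~\cite[\S10.1]{FQ}. So assume that $n\geq5$.

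Choose an equivalence $\Shv(M)\simeq\Shv(N)$ for each partner $N$. By Lemma~\ref{lem:forms}, the resulting marked forms of $M$ fall into finitely many classes. Fix a partner $N_0$, with cohomology isomorphism $\phi_0$, and let $N$ be another partner in the same class. There is a homotopy equivalence $h\colon N\to N_0$ with $h^*\phi_0=\phi$ on rational cohomology. By Theorem~\ref{main:pontryagin},
\begin{equation}\label{eq:tangential}
h^*\cL(N_0)=h^*\phi_0(\cL(M))=\phi(\cL(M))=\cL(N).
\end{equation}

We now use topological surgery~\cite[Essay~V]{KS}. Since $N_0$ is simply connected, the normal invariant embeds its structure set in $[N_0,G/\Top]$. The latter is a finitely generated abelian group. An element is torsion exactly when the associated stable bundle has trivial rational Pontryagin classes. By~\eqref{eq:tangential}, the normal invariant of $h$ is torsion. So there are only finitely many possibilities for $h$ in the structure set, and hence for the homeomorphism type of $N$.
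\end{proof}

A closed manifold of dimension other than four has finitely many smooth structures. In those dimensions, $M$ therefore has only finitely many smooth partners up to diffeomorphism.

\begin{proof}[Proof of Theorem~\ref{main:reconstruction}]
The reduction of $\phi$ modulo $2$ is multiplicative by~\eqref{eq:dga}, and it commutes with Steenrod squares by Theorem~\ref{main:stable}. So it preserves Wu classes, and hence Stiefel--Whitney classes.

(i) The manifold $N$ is a simply connected homology sphere. It is a sphere by the topological Poincar\'e conjecture, which is known in all dimensions.

(ii) A simply connected closed $5$-manifold is smoothable, since its Kirby--Siebenmann class lies in a zero group. By Barden's classification~\cite{Barden}, it is determined by its second homology group together with the homomorphism $w_2\colon H_2\to\ZZ/2$. These data agree for $M$ and $N$.

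(iii) Put $q=4k$. Up to homotopy, each of $M$ and $N$ is obtained from a wedge $Y$ of $q$-spheres by attaching one $2q$-cell. Identify the two wedges using $\phi$, and orient the top cells so that $\phi$ has degree one. Let $\beta_M,\beta_N\in\pi_{2q-1}(Y)$ be the attaching maps.

The stable equivalence of Theorem~\ref{main:stable} restricts to the identity of $\Sigma^\infty Y$ and has degree one on the top cell. So $\beta_M-\beta_N$ is stably trivial. By Hilton's theorem and the EHP sequence, it is an integral combination of the Whitehead products $[s_i,s_j]$, $i\leq j$, of the inclusions $s_i\colon S^q\to Y$. The cup product form of a mapping cone is additive in the attaching map. Since $q$ is even, it detects all nonzero combinations of these Whitehead products. As $\phi$ is multiplicative, we get $\beta_M=\beta_N$. So $\phi$ is induced by a homotopy equivalence $h\colon N\to M$.

The structure set of $M$ is $[Y,G/\Top]=H^q(M;\pi_q(G/\Top))$. This group is torsion-free because $4$ divides $q$, and it is detected by the rational class $p_k$. By Theorem~\ref{main:pontryagin}, $h$ represents the trivial element. So $h$ is homotopic to a homeomorphism.

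(iv) In dimension four, smooth simply connected closed manifolds with isomorphic intersection forms are homeomorphic~\cite[\S10.1]{FQ}. In dimension six, smooth simply connected closed manifolds with torsion-free homology are classified by the third Betti number, the cubic form on $H^2$, and the classes $w_2$ and $p_1$~\cite{Wall,Jupp}. The integral class $p_1$ is determined by its rational image, since $H^4$ is torsion-free. So $\phi$ preserves all of these invariants, and $M$ and $N$ are in fact diffeomorphic.
\end{proof}

\end{document}
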